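\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),font=\normalfont}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\A{\mathbb A}
\def\P{\mathbb P}\def\T{\mathbb T}\def\Gm{\mathbb G_{\mathrm m}}\def\1{\mathbf 1}
\def\K{\mathrm K}\def\MW{\mathrm{MW}}\def\GW{\mathrm{GW}}\def\MS{\mathrm{MS}}
\def\Sm{\mathrm{Sm}}\def\RG{\mathrm R\Gamma}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cF{\mathcal F}\def\cK{\mathcal K}
\def\cH{\mathcal H}\def\cC{\mathcal C}
\newcommand{\an}[1]{\langle #1\rangle}
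\DeclareMathOperator{\map}{map}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator*{\colim}{colim}

\title{The zero line of the motivic sphere without $\A^1$-invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the zero line of the sphere in the category $\MS$ of non-$\A^1$-invariant motivic spectra over every local ring that is ind-smooth over a ring of dimension zero, for instance over an Artinian local ring of any characteristic. The answer is Milnor--Witt K-theory, improved in the manner of Gabber and Kerz when the residue field is finite, and the groups below the zero line vanish. In particular, the endomorphism ring of the sphere is the Grothendieck--Witt ring. The computation fails for some local rings of dimension one and for some henselian local rings of dimension two.
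\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a derived ring $A$, consider the category $\MS_A$ of motivic spectra of Annala, Hoyois and Iwasa \cite{AI,AHI,atiyah}, with unit $\1$ and Tate circle $\T=\Sigma^{-1}\P^1$. Hoyois defines elements $\eta$ of degree $-1$ and $[a]$ of degree $1$ in the graded ring $\pi_0\map(\1_A,\T^{\otimes *})$, for $a\in\pi_0A^\times$. He proves \cite[Theorem 1.1]{Hoy} that they satisfy the Steinberg relation $[a][1-a]=0$ and the Hopf relations
\[
[ab]=[a]+[b]+\eta[a][b],\qquad \eta[a]=[a]\eta,\qquad \eta(\eta[-1]+2)=0.
\]
These generators and relations define the Milnor--Witt K-theory of $\pi_0A$, so his theorem amounts to a ring map
\[
\sigma_A\colon \K^\MW_*(A)\to\pi_0\map(\1_A,\T^{\otimes *}).
\]
Our purpose is to show that, for a large class of local rings, there are no further generators and no further relations.

Finite residue fields call for the correction introduced by Gabber and Kerz in Milnor K-theory \cite{Kerz2}. If $A$ is local with maximal ideal $\mathfrak m$, let $A(s)$ be the localization of $A[s]$ at $\mathfrak mA[s]$, and let $\hat\K^\MW_*(A)$ be the equalizer of
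\[
\K^\MW_*(A(s))\rightrightarrows\K^\MW_*(A(s_1)(s_2)).
\]
This is $\K^\MW_*(A)$ when the residue field is infinite.

\begin{theorem}[The zero line, Theorem~\ref{thm:main}]\label{intro:main}
Let $A$ be a local derived ring that is ind-smooth over a derived ring of Krull dimension $0$. Then $\map(\1_A,\T^{\otimes n})$ is connective for all $n\in\Z$, and $\sigma_A$ extends to an isomorphism of graded rings
\[
\hat\K^\MW_*(A)\simeq\pi_0\map(\1_A,\T^{\otimes *}).
\]
\end{theorem}

The hypothesis covers all Artinian local rings, all regular local rings containing a field, and the rings $B/p^n$ for $B$ unramified regular local of mixed characteristic $(0,p)$. No prime is inverted, and residue characteristic $2$ is allowed.

\begin{theorem}[The endomorphism ring, Corollary~\ref{cor:GW}]
For $A$ as above, $\pi_0\map(\1_A,\1_A)$ is the Grothendieck--Witt ring $\GW(\pi_0A)$ of nondegenerate symmetric bilinear forms. Over $\Z/4$ it is additively $\Z\oplus\Z/4$, and $\an{-1}-1$ has order $4$.
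\end{theorem}

The $\A^1$-invariant sphere does not see nilpotents: over $\Z/4$ its endomorphism ring is $\Z$. Since the sphere of $\MS$ does see them, one might hope that Theorem~\ref{intro:main} holds for all local rings, or at least for all henselian ones. Neither is true.

\begin{theorem}[Singular local rings, Proposition~\ref{prop:counter}]
The map $\sigma_A$ is not surjective for the local ring of a nodal cubic over $\C$ at its node, nor for the henselization of the complex surface $xyz+x^4+y^4+z^4=0$ at the origin.
\end{theorem}

So the bound on the dimension of the base in Theorem~\ref{intro:main} is optimal. We do not settle the cases of general henselian rings of dimension one and of regular rings of mixed characteristic, nor whether $\sigma_A$ is injective for all local rings with infinite residue field.

In $\A^1$-homotopy theory, the zero line was computed by Morel over fields \cite{Morel}, and his result extends to regular local rings containing an infinite field of characteristic not $2$ by \cite{GSZ}. Hence $\sigma_A$ is split injective in these cases \cite[Remark 5.8]{Hoy}. The closest earlier work is that of Burghardt \cite[Theorem 3.1.1, Remark 3.1.3]{Bur}. He shows that the sphere of $\MS$ becomes $\A^1$-invariant after inverting the residue characteristics, if the base is regular or is killed by a nonzero integer. This gives Theorem~\ref{intro:main} for regular local $\Q$-algebras, and after inverting $p$ for Artinian rings of residue characteristic $p$. It also gives $\an{-1}=1$ in $\MS_{\Z/4}[\frac12]$, which was asked in \cite[Remark 5.7]{Hoy}. In residue characteristic $p$, however, the contribution of the nilpotents is $p$-power torsion, so it is out of reach of this comparison. For motivic cohomology, the analogue of Theorem~\ref{intro:main} is the Nesterenko--Suslin isomorphism of \cite{EM,Bouis}.

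The proof of Theorem~\ref{intro:main} makes no use of $\A^1$-localization. It follows Morel's strategy of making the sheaf $\K^\MW_*$ into a motivic spectrum. We construct residue maps on the Milnor--Witt K-theory of local rings (Sections~\ref{sec:tr} and~\ref{sec:res}), prove that residues force the vanishing of Nisnevich cohomology on local rings (Section~\ref{sec:coh}), and derive blowup excision from the cohomology of $\P^1$ (Section~\ref{sec:hm}).

\subsection*{Conventions}
As in \cite{Hoy}, $\MS$ is the Nisnevich-local version of the theory. For $E\in\MS_S$, we let $E(n)$ be the sheaf of spectra $X\mapsto\map(X_+,\T^{\otimes n}\otimes E)$ on $\Sm_S$, and $\underline\pi_jE(n)$ its homotopy sheaves. We put $\an a=1+\eta[a]$ and $\epsilon=-\an{-1}$. The following facts are taken from \cite[\S2, Lemma 3.3, Proposition 5.2]{Hoy}. The Mayer--Vietoris map $\partial\colon\T\to\Gm$ has a retraction $r$ in $\MS$, and $[a]=r\circ a$. The transposition of $\T^{\otimes2}$ is $\epsilon$. Finally, $\an{a^2}=1$.

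An algebra is \emph{essentially smooth} if it is a filtered colimit of smooth algebras along \'etale maps. Presheaves are extended to such algebras by taking colimits. Units, polynomials and closed subsets of a derived ring refer to its $\pi_0$. Cohomology is Nisnevich cohomology.

\section{The transfers in Milnor--Witt K-theory}\label{sec:tr}

In this section and the next, rings are classical and $A$ is a local ring with infinite residue field $k$. We construct transfers by the method of Bass and Tate \cite{BT}. For Milnor K-theory, this method was adapted to local rings by Kerz, using generic factorizations due to Gabber \cite{Kerz}. For Milnor--Witt K-theory of fields, see \cite{Morel}.

Let $\Gamma$ be an abelian group with an element $-1$ of square $1$. Denote by $\Lambda(\Gamma)$ the graded ring generated by $\eta$ and the $[a]$ for $a\in\Gamma$, subject to the Hopf relations and to $[1]=0=[a][-a]$. The formal computations of \cite[Lemmas 3.5, 3.7 and 3.16]{Morel} use only these relations. They show that the $\an a$ are central and multiplicative in $a$, that
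\[
[ab]=[a]+\an a[b],\quad [a^{-1}]=\epsilon[a],\quad [a][b]=\epsilon[b][a],\quad [a]^2=[a][-1],\quad \an{a^2}=1,
\]
and that $\Lambda(\Gamma\times\pi^\Z)$ is free over $\Lambda(\Gamma)$ with basis $1,[\pi]$. Moreover, $\Lambda(\Gamma/\Gamma')$ is the quotient of $\Lambda(\Gamma)$ by the $[a]$ with $a\in\Gamma'$.

If $\Gamma$ is a group of units in a ring $B$, the \emph{Steinberg ideal} is generated by the $[a][1-a]$ with $a,1-a\in\Gamma$. We let $\K_*(B)$ be the quotient of $\Lambda(B^\times)$ by this ideal. If $B$ is local with infinite residue field, then $\K_*(B)=\K^\MW_*(B)$ by \cite[Lemma 4.4]{Sch}.

Call a polynomial in $A[t]$ \emph{unitary} if its leading coefficient is a unit. Two unitary polynomials are \emph{coprime} if they generate the unit ideal, or equivalently have no common root in $\bar k$. A \emph{family} is a finite set $\cS$ of pairwise coprime nonconstant monic polynomials, and $\Gamma_\cS$ is the group of fractions generated by $\cS$ and $A^\times$. Some polynomials \emph{can be adjoined} to $\cS$ if they are unitary, pairwise coprime, and coprime to the members of $\cS$. They then belong to $\Gamma_{\cS'}$ for a family $\cS'\supset\cS$. A choice of parameters in $A$ is \emph{generic} if its reduction lies in a suitable dense open set, which may depend on earlier choices. Such choices exist because $k$ is infinite.

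Let $\pi$ be monic and nonconstant, and let $\Gamma=\Gamma'\times\pi^\Z$, where $\Gamma'\ni-1$ consists of fractions of unitary polynomials coprime to $\pi$. The tame symbol is
\[
\partial_\pi\colon\Lambda(\Gamma)\to\K_{*-1}(A[t]/\pi),\qquad \alpha+[\pi]\beta\mapsto\bar\beta\qquad(\alpha,\beta\in\Lambda(\Gamma')).
\]
It kills the Steinberg ideal. Indeed, it factors through the ring $\K_*(A[t]/\pi)\oplus[\pi]\K_{*-1}(A[t]/\pi)$, in which the image of $[a][1-a]$ is a Steinberg element, has a factor $[1]$, or has the form $[b][-b]$, according to the orders of $a$ and $1-a$ along $\pi$. Similarly, taking leading terms maps any group $\Gamma$ of fractions of unitary polynomials to $A^\times\times t^\Z$. The coefficient of $[t]$ then defines a map $\partial_\infty\colon\Lambda(\Gamma)\to\K_{*-1}(A)$ that kills the Steinberg ideal.

\begin{proposition}\label{prop:tr}
There are unique homomorphisms $\tr_\pi\colon\K_*(A[t]/\pi)\to\K_*(A)$ such that, for every family $\cS$,
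\begin{equation}\label{eq:rec}
\sum_{\pi\in\cS}\tr_\pi\partial_\pi=\partial_\infty\quad\text{on }\Lambda(\Gamma_\cS).
\end{equation}
They are natural in $A$, and $\tr_{t-a}$ is the identity.
\end{proposition}

\begin{proof}
We construct $\tr_P$ by induction on $d=\deg P$, proving \eqref{eq:rec} for families of degree $\leq d$ at the same time. If $d=1$, we put $\tr_P=\mathrm{id}$ and go to Step 4.

Let $d\geq2$ and $B=A[t]/P$. Identify $B$ with the module $V$ of polynomials of degree $<d$, and write $g*p\in V$ for the product in $B$. In Steps 1--3, the members of all families have degree $<d$ and are coprime to $P$. Put
\[
\rho=\partial_\infty-\sum_{\pi\in\cS}\tr_\pi\partial_\pi\quad\text{on }\Lambda(\Gamma_{\cS\cup\{P\}}),\qquad \tau(\beta)=\rho([P]\beta)\quad\text{for }\beta\in\Lambda(\Gamma_\cS).
\]
These maps are compatible with enlarging $\cS$. The map $\rho$ kills the Steinberg ideal, and it kills $\Lambda(\Gamma_\cS)$ by induction. Expanding the Steinberg element $[P\gamma'][\gamma]$, we find:
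\begin{equation}\label{eq:good}
\text{if }\gamma,\gamma'\in\Gamma_\cS\text{ and }1-\gamma=P\gamma',\text{ then $\tau$ kills the ideal generated by }[\gamma].
\end{equation}

\emph{Step 1: $\tau$ factors through $\Lambda(\bar\Gamma_\cS)$, where $\bar\Gamma_\cS$ is the image of $\Gamma_\cS$ in $B^\times$.}
We claim that, for $g\in\Gamma_\cS$ and generic $p\in V$,
\begin{equation}\label{eq:move}
\tau([gp]\beta)=\tau([g*p]\beta)\quad\text{for all }\beta\in\Lambda(\Gamma_\cS).
\end{equation}
The elements $g$ with this property form a subgroup containing $A^\times$, because $[gp]=[g]+\an g[p]$ and $p\mapsto g*p$ is a linear automorphism. So let $g\in\cS$ have degree $e$, and write $gp=p'+fP$ with $p'=g*p$. Each of $p,p',f$ is generic, of degree $d-1,d-1,e-1$ respectively. Since $e<d$, the polynomial $f$ does not depend on the constant term of $p$, so $p$ and $f$ are coprime. The equation then shows that $p,p',f$ can be adjoined to $\cS$, and \eqref{eq:move} follows from \eqref{eq:good} for $p'/gp$.

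Now let $\gamma\in\Gamma_\cS$ have image $1$. Then \eqref{eq:move} reads $\tau(\an p[\gamma]\beta)=0$, and we must remove the factor $\an p$. The proof of this equality used finitely many auxiliary polynomials, determined by $p$, and it remains valid if $\cS$ is enlarged by polynomials coprime to these. Take $p=q*q'$ with $(q,q')\in V^2$ generic. The pairs $(p,q)$ and $(p,q')$ are generic as well, so we may adjoin $q,q'$ and obtain $\tau(\an{pqq'}[\gamma]\beta)=0$. As in the previous paragraph, \eqref{eq:good} applies to $p/qq'$. Hence $\tau([\gamma]\beta)=0$.

\emph{Step 2: $\tau$ extends to $\Lambda(B^\times)$.}
A unit of $B$ can be written $p_1*p_2*p_3$ with $(p_1,p_2)$ generic, and then any two of the $p_i$ form a generic pair. So the $p_i$ can be adjoined to any given family. Given two families $\cS$ and $\cS'$, there is therefore a third one $\cS''$, coprime to both, such that $\bar\Gamma_{\cS''}$ contains $\bar\Gamma_\cS$, $\bar\Gamma_{\cS'}$ and any given unit. By Step 1 for $\cS\cup\cS''$ and $\cS'\cup\cS''$, the maps $\tau$ for $\cS$ and $\cS'$ are restrictions of the one for $\cS''$.

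\emph{Step 3: $\tau$ kills the Steinberg ideal.}
Let $a,1-a\in B^\times$. It suffices to find polynomials $g\equiv ag'\bmod P$ such that $g,g',g'-g$ lie in $\Gamma_{\cS'}$, for some enlargement $\cS'$ of a given family $\cS$.

Suppose first that the image $\bar a\in B\otimes_Ak$ does not lie in $k$. Take $g'\in V$ generic and $g=a*g'$. Each of $g,g',g'-g$ is generic, so we only need $g$ and $g'$ to be coprime. The linear forms $g'\mapsto g'(z)$ and $g'\mapsto g(z)$ are independent for all but finitely many $z\in\bar k$. Otherwise all the evaluations would be eigenvectors of the transpose of $\bar a$, and since any $d$ of them form a basis, $\bar a$ would be a scalar. A dimension count now shows that $g$ and $g'$ have no common root.

Suppose next that $\bar a\in k$, and lift it to $c\in A$. For $g'$ of degree $\leq d$, put $g=cg'+P+(a-c)*g'$, which reduces to $\bar ag'+P$. For $z_0,z_1,z_2\in A$ with distinct reductions, the equations
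\[
g'(z_0)=g(z_1)=(g'-g)(z_2)=0
\]
are affine in $g'$ and independent over $k$, as $d\geq2$. Their solutions $(z_0,z_1,z_2,g')$ form an affine bundle over an open subset of $\A^3$, whose special fibre dominates the space of all $g'$. For a generic solution, $g,g',g'-g$ are thus unitary of degree $d$, separable over $k$, pairwise coprime, and coprime to $P$ and $\cS$. Each is the product of a linear factor and a factor of degree $d-1$, and these six factors can be adjoined.

We define $\tr_P$ to be the map induced by $\tau$. Then \eqref{eq:rec} holds for families with at most one member of degree $d$. Uniqueness and naturality are clear from Step 2.

\emph{Step 4: Families with several members of degree $d$.}
Both sides of \eqref{eq:rec} kill the Steinberg ideal. We argue by induction on the number of factors $[P_i]$ with $\deg P_i=d$ in a monomial. Let $P_1\neq P_2$ be two of them. For $u$ of degree $\leq d$, write $pP_1+qP_2=u$ with $\deg p,\deg q<d$. If $d=1$, take $u=1$, so that $p$ and $q$ are units.

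If $d\geq2$, take $u=(t-z)u'$ with $(z,u')$ generic, so that $u$ is generic. The linear maps $u\mapsto p$ and $u\mapsto q$ are surjective. So is $u\mapsto(p(y),q(y))$ for each $y\in\bar k$, as one sees from $u=P_1$ and $u=P_2$. Hence $p$ and $q$ are coprime, and $p,q,t-z,u'$ can be adjoined.

In both cases, the Steinberg element $[pP_1/u][qP_2/u]$ is the sum of $\an{pq}[P_1][P_2]$ and of terms with fewer factors of degree $d$. This completes the induction.
\end{proof}

\section{The residues in Milnor--Witt K-theory}\label{sec:res}

Tame symbols are not defined on elements such as $[t][t-a]$ with $a\neq0$ in the maximal ideal. We now construct residues for all symbols, in the spirit of the Contou-Carr\`ere symbol, by forcing the reciprocity law. The basic tool is a version of an identity of Dennis and Stein \cite{DS}.

\begin{lemma}\label{lem:DS}
Let $x,y$ be elements of a ring such that $-1,x,1-x,1-y,1-xy$ lie in a group of units $\Gamma$, and let $\Gamma_0$ be generated by $-1,1-x,1-y,1-xy$. Modulo the Steinberg ideal of $\Lambda(\Gamma)$, we have:
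\begin{enumerate}
\item $[1-xy][x]\in[1-y]\Lambda(\Gamma_0)+[1-xy]\Lambda(\Gamma_0)$.
\item $[1-x][1-y]\in[1-xy]\Lambda(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=(1-x)^{-1}$, $u=(1-xy)w$ and $v=-(1-y)w$. Then $1-u=xv$ and $[w][x]=0$, so
\[
0=[u][xv]=[u][v]+\an v[1-xy][x].
\]
Modulo $[1-xy]\Lambda(\Gamma_0)$, we have $[u][v]\equiv[w][-w(1-y)]=\epsilon\an{-w}[1-x][1-y]$. Both claims follow.
\end{proof}

\begin{corollary}\label{cor:DS}
Let $B$ be a local ring with infinite residue field, let $x_1,\dots,x_m\in B$, and let $\gamma\in1+x_1\cdots x_mB$ be a unit. Then $[\gamma][x_1]\cdots[x_m]\in\K_*(B[1/x_1\cdots x_m])$ comes from $\K_*(B)$.
\end{corollary}

\begin{proof}
Write $\gamma=1-xy$ with $x=cx_1$ and $y\in x_2\cdots x_mB$. For generic $c$, both $1-x$ and $1-y$ are units of $B$. Now use Lemma~\ref{lem:DS}(i) and induction on $m$.
\end{proof}

For $P\in A[t]$ monic, let $A\{P\}$ be the henselization of $A[t]$ along $P$, which is a semilocal ring. Let $W_P$ be the group generated by the monic divisors of the powers of $P$. If $f\in A\{P\}$ divides a power of $P$, it is a nonzerodivisor in every fibre over $A$. So $A\{P\}/f$ is a quotient of $A[t]$ that is finite free over $A$, and it equals $A[t]/P_1$ for a unique monic $P_1$. Consequently
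\[
A\{P\}[1/P]^\times=W_P\times A\{P\}^\times.
\]
For a family $\cS$ coprime to $P$, put
\[
\rho_P=\partial_\infty-\sum_{\pi\in\cS}\tr_\pi\partial_\pi\colon\Lambda(W_P\times\Gamma_\cS)\to\K_{*-1}(A).
\]
This map kills the Steinberg ideal, and it kills $\Lambda(\Gamma_\cS)$ by \eqref{eq:rec}.

\begin{lemma}\label{lem:cont}
Let $P_1,\dots,P_m$ be nonconstant monic divisors of powers of $P$, and let $\gamma\in\Gamma_\cS$ be congruent to $1$ modulo $PP_1\cdots P_m$. Then $\rho_P([\gamma][P_1]\cdots[P_m]\beta)=0$ for all $\beta\in\Lambda(\Gamma_\cS)$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being \eqref{eq:rec}. Write $\gamma=U/U'$ with coprime polynomials $U,U'\in\Gamma_\cS$. Inverting $\gamma$ if necessary, we may assume $\deg U\leq\deg U'$. Write $U'-U=P_1f$, so that $\deg f<\deg U'$ and $PP_2\cdots P_m$ divides $f$. For generic $c\in A$, put $x=cP_1$ and $y=f/cU'$, so that $\gamma=1-xy$.

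The polynomials $1-cP_1$ and $cU'-f$ are unitary. They are coprime to $P$ and $\cS$, since $U'$ and $f$ have no common root. They are coprime to each other, since a common root would be a root of $U$. After adjoining them, Lemma~\ref{lem:DS}(i) reduces the claim to the case $m-1$ for $\gamma$ and $1-y$.
\end{proof}

\begin{construction}[The residue]
Let $W\subset W_P$ be generated by finitely many monic divisors of powers of $P$. By Lemma~\ref{lem:cont}, there is an $N$, depending only on $W$, such that $\rho_P$ factors on $\Lambda(W\times\Gamma_\cS)$ through the reduction of $\Gamma_\cS$ modulo $P^N$. Every unit modulo $P^N$ is represented by a monic polynomial coprime to any given one. As in Step 2 above, the maps $\rho_P$ therefore glue to a map on $\Lambda(W\times(A[t]/P^N)^\times)$. Letting $W$ and $N$ grow, we obtain a map $\res_P$ on $\Lambda(A\{P\}[1/P]^\times)$.

This map kills the Steinberg ideal. Indeed, an equation $a+b=1$ between units can be written $uP_1+vP_2=P^m$ with $u,v\in A\{P\}^\times$. Choose a polynomial $U\equiv u\bmod P^NP_2$. Then $UP_1+U'P_2=P^m$ for a polynomial $U'\equiv v\bmod P^N$. Replace $(U,U')$ by $(U+P^NP_2f,\,U'-P^NP_1f)$ with $f$ generic of large degree. Now $U$ and $U'$ can be adjoined to any given family, and $\rho_P$ kills the multiples of $[UP_1/P^m][U'P_2/P^m]$. We thus have a homomorphism
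\[
\res_P\colon\K_{*+1}(A\{P\}[1/P])\to\K_*(A).
\]
It is natural in $A$ and depends only on the zero set of $P$.
\end{construction}

\begin{proposition}\label{prop:res}
\leavevmode
\begin{enumerate}
\item $\res_P$ kills the image of $\K_*(A\{P\})$.
\item If $P=P'P''$ with $P'$ and $P''$ monic and coprime, then $\res_P=\res_{P'}+\res_{P''}$.
\item If $P(a)=0$ and $\alpha\in\K_*(A\{P\})$, then $\res_P([t-a]\alpha)=\alpha(a)$.
\item $\res_P=\partial_\infty$ on $\Lambda(W_P\times A^\times)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertions (i) and (iii) are \eqref{eq:rec} for $\cS$ and $\cS\cup\{t-a\}$, and (iv) holds by definition.

In (ii) we have $A\{P\}=A\{P'\}\times A\{P''\}$. Scaling by generic constants shows that the units of $A\{P\}[1/P]$ are generated by those of the form $(a,1)$ and $(1,b)$ with $1-a\in A\{P'\}^\times$ and $1-b\in A\{P''\}^\times$. On a monomial involving only the first kind, $\res_{P''}$ vanishes, while $\res_P$ and $\res_{P'}$ are computed by the same element of $\Lambda(W_{P'}\times\Gamma_\cS)$. The second kind is symmetric.

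It remains to show that $\res_P([(a,1)][(1,b)]\beta)=0$. Choose $W$ containing $P'$, $P''$ and the $W_P$-components of all the units involved, and choose $N\geq1$ accordingly. Put $x=(1-a,P^N)$ and $y=(P^N,1-b)$. In $W\times(A[t]/P^N)^\times$ we have $1-x=(a,1)$, $1-y=(1,b)$ and $1-xy=1$. We conclude by Lemma~\ref{lem:DS}(ii).
\end{proof}

Suppose that $A$ is henselian. For a closed point $z\in\A^1_k$, let $\cO_z$ be the henselization of $A[t]$ at $z$. Thus $A\{P\}=\prod_{P(z)=0}\cO_z$. Let $L_z$ be obtained from $\cO_z$ by inverting all monic polynomials. By Weierstrass preparation, it is the local ring of $\cO_z$ at the generic point of the special fibre. Let $\cO_\infty$ be the Zariski local ring of $\P^1_A$ at the closed point $\infty$. Its spectrum is the intersection of the open sets $\P^1_A-\{P=0\}$. The maps $\res_P$ with $A\{P\}=\cO_z$ are compatible by construction, so they define $\res_z\colon\K_{*+1}(L_z)\to\K_*(A)$.

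\begin{proposition}\label{prop:P1}
If $A$ is henselian, then multiplication by $[t]$ is an isomorphism
\[
\lambda\colon\K_n(A)\to\operatorname{coker}\Bigl(\K_{n+1}(\cO_\infty)\to\bigoplus_z\K_{n+1}(L_z)/\K_{n+1}(\cO_z)\Bigr).
\]
\end{proposition}

\begin{proof}
Let $M=\cO_\infty^\times\times t^\Z$ be the group of all fractions of unitary polynomials. By Proposition~\ref{prop:res}(ii,iv),
\begin{equation}\label{eq:rec2}
\textstyle\sum_z\res_z=\partial_\infty\quad\text{on }\Lambda(M).
\end{equation}
Hence $\sum_z\res_z$ is a retraction of $\lambda$.

Let $c_z\colon\K_{n+1}(L_z)\to\operatorname{coker}\lambda$ be the canonical map, and put $c_P=\sum_{P(z)=0}c_z$. For $\alpha\in\K_n(\cO_\infty)$, the element $[t](\alpha-\alpha(\infty))$ comes from $\K_{n+1}(\cO_\infty)$ by Corollary~\ref{cor:DS}. So $\sum_zc_z=0$ on $\Lambda(M)$.

We claim that $c_P([P]\alpha)=0$ for $\alpha\in\Lambda(A\{P\}^\times)$. By Corollary~\ref{cor:DS}, the units occurring in $\alpha$ only matter modulo $P$. By Step 2 of Proposition~\ref{prop:tr}, we may then assume that $\alpha\in\Lambda(\Gamma_\cS)$ for a family $\cS$ of degree $<\deg P$. Now $c_P([P]\alpha)=-\sum_{\pi\in\cS}c_\pi([P]\alpha)$, which vanishes by induction on the degree.

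Finally, by Corollary~\ref{cor:DS} again, every class in $\K_{n+1}(L_z)/\K_{n+1}(\cO_z)$ comes from some $\Lambda(W_P\times\Gamma_\cS)$ with $A\{P\}=\cO_z$. There we have $c_z=-\sum_{\pi\in\cS}c_\pi=0$ by the claim.
\end{proof}

\section{The cohomology of presheaves with residues}\label{sec:coh}

From now until Theorem~\ref{thm:inf}, $R$ is a zero-dimensional local derived ring with infinite residue field. An essentially smooth local $R$-algebra $A$ has a unique minimal prime, and we write $A_\xi$ for the localization there. The ring $A_\xi$ is zero-dimensional, hence henselian. The notations $A\{P\}$, $\cO_z$, $L_z$ and $\cO_\infty$ keep their meaning for derived rings.

\begin{definition}
A \emph{presheaf with residues} is a presheaf $F_*$ of graded $\K^\MW_*$-modules on smooth affine $R$-schemes, together with homomorphisms
\[
\res_P\colon F_{n+1}(A\{P\}[1/P])\to F_n(A)
\]
for $A$ essentially smooth local and $P$ monic. These must be natural in $A$, depend only on the zero set of $P$, and satisfy (i), (ii) and the case $a=0$ of (iii) in Proposition~\ref{prop:res}. We call the last condition the \emph{Cauchy formula}.
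\end{definition}

We have just seen that $\K_*$ is an example. Motivic spectra provide others.

\begin{construction}[The residues of a motivic spectrum]\label{cst:E}
Let $E$ be a motivic spectrum; the base can be arbitrary here. Since $r\partial=\mathrm{id}$, the Mayer--Vietoris boundary of $[t]\alpha$ defines a decomposition
\begin{equation}\label{eq:pbf}
\pi_{j-1}E(n+1)(\P^1_A)=\pi_{j-1}E(n+1)(A)\oplus\pi_jE(n)(A).
\end{equation}
By Nisnevich excision, a class in $\pi_jE(n+1)(A\{P\}[1/P])$ has a boundary on $\P^1_A$ with support in $\{P=0\}$. We define $\res_P$ to be its second component in \eqref{eq:pbf}, with the sign for which $\res_t([t]\alpha)=\alpha$ when $\alpha$ is constant. Conditions (i) and (ii) are clear.

For the Cauchy formula, let $V\to\A^1_Y$ be \'etale with $\{t=0\}=Y$, and let $\alpha$ be a class on $V$. We must see that the boundary of $[t]\alpha$, with support in $Y$, depends only on $\alpha|_Y$. This boundary is induced by
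\[
V/(V-Y)\xrightarrow{(t,\mathrm{id})}\A^1/\Gm\otimes V_+\to\Sigma\Gm\otimes V_+\xrightarrow{r}\P^1\otimes V_+.
\]
The map $\A^1/\Gm\to\P^1$ occurring here is Tang's Gysin map \cite[Lemma 4.5]{Hoy}. Gysin maps are linear and functorial for transverse maps of pairs (\cite{Tang}, \cite[Theorem 2.3(i)]{atiyah}). So the composite factors through $\P^1\otimes Y_+$, as required. Thus $\pi_jE(*)$ is a presheaf with residues.
\end{construction}

The next lemma is a form of Quillen's trick \cite[\S7]{Qui}.

\begin{lemma}\label{lem:curve}
Let $X$ be a smooth affine irreducible $R$-scheme of positive dimension, let $A$ be a local ring of $X$, and let $f\in\cO(X)$ be generically invertible. Then there are a monic polynomial $P=tQ$ over $A$ and a map $q\colon\Spec A\{P\}\to X$ such that $q|_{t=0}$ is the canonical map and $q^*f$ is a unit times $Q$. In particular, $Q(0)$ is invertible in $A_\xi$.
\end{lemma}

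\begin{proof}
Apply Gabber's presentation theorem \cite[Theorem 3.1.1]{CHK} over the residue field of $R$, and lift the coordinate functions to $R$. We get an open $U\subset X$ containing $\Spec A$ and a smooth map $U\to U_0$ of relative dimension $1$ such that $\{f=0\}\cap U$ is finite over $U_0$. The smooth $A$-curve $C=U\times_{U_0}\Spec A$ has a diagonal section $\Delta$, and the relative divisor $Z=\Delta+\{f=0\}$ is finite and flat over $A$. Let $B$ be the semilocal ring of $C$ at the closed points of $Z$. The rest of the argument can be carried out on $\pi_0$, since \'etale algebras do not depend on the derived structure.

A finite subscheme of a smooth curve over an infinite field is monogenic, because its generators form an open subset of an affine space that is geometrically nonempty. Apply this to the first infinitesimal neighbourhood of the closed points of $Z$ in the special fibre of $C$. Lift a generator to $t\in B$, and subtract $t|_\Delta$. Then $A[t]\to B$ is essentially \'etale, and by Nakayama's lemma $\cO(Z)=A[t]/P$ for a monic $P=tQ$.

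The kernel of $B/P\to\cO(Z)$ is generated by an idempotent, as this map is a retraction of an essentially \'etale map. It also lies in the radical, so it is zero. Hence the henselization of $B$ along $P$ is $A\{P\}$. Moreover, $t$ is an equation for $\Delta$, so that $(Q)=(f)$. We let $q$ be induced by the projection $C\to X$.
\end{proof}

The following theorem plays the role of Voevodsky's results on homotopy invariant presheaves with transfers \cite{Voe}.

\begin{theorem}\label{thm:coh}
Let $F$ be a presheaf with residues and $\cF$ its Nisnevich sheafification. For every essentially smooth local $R$-algebra $A$ and all $n$:
\begin{enumerate}
\item $F_n(A)\to F_n(A_\xi)$ is injective.
\item $F_n(A)=\cF_n(A)$.
\item $H^i(A,\cF_n)=0$ for $i>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By continuity, it suffices to prove each assertion for a local ring $A$ of some $X$ as in Lemma~\ref{lem:curve}. We may assume that the class under consideration is defined on $X$.

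(i) Let $\alpha\in F_n(X)$ vanish on $X[1/f]$. Then $\alpha|_A=\res_P([t]q^*\alpha)=0$ by the Cauchy formula. Applying this to henselian rings, we also see that a section of $\cF$ is determined by its generic germs.

(ii) Let $\alpha\in\cF_n(X)$, and choose $f$ such that $\alpha|_{X[1/f]}$ comes from some $\alpha_0\in F_n(X[1/f])$. Put $a=\res_P([t]q^*\alpha_0)\in F_n(A)$. Over $A_\xi$ the polynomials $t$ and $Q$ are coprime, so
\[
a|_{A_\xi}=\alpha|_{A_\xi}+\res_Q([t]q^*\alpha_0).
\]
The last term is a sum over the factors $\cO_z$ of $A_\xi\{Q\}$. Both $\cO_z$ and $\cO_z[1/Q]$ are henselian local rings, so $F$ and $\cF$ agree on them. Thus $[t]q^*\alpha_0$ extends to each $\cO_z$, and its residue vanishes. It follows that $a$ maps to $\alpha|_A$. Injectivity follows from (i).

(iii) We use induction on $i\geq1$, for all $A$ and $n$ at once. Put $Y=\Spec A$. Let $\cC$ be the complex of sheaves on the small Nisnevich site of $Y$ associated with
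\[
Y'\mapsto\colim_{P\text{ monic}}\RG_{\{P=0\}}(\A^1_{Y'},\cF_{n+1}).
\]
Its stalk at a henselian local ring $B$ is $\bigoplus_z\fib(\RG(\cO_z,\cF_{n+1})\to\RG(L_z,\cF_{n+1}))$, with $\cO_z$ and $L_z$ formed over $B$. The rings $L_z$ are essentially smooth and local. By (i), (ii) and the induction hypothesis, $\cH^j\cC=0$ for $1\neq j\leq i$, and the stalk of $\cH^1\cC$ is $\bigoplus_zF_{n+1}(L_z)/F_{n+1}(\cO_z)$. Therefore
\begin{equation}\label{eq:inj}
H^i(Y,\cH^1\cC)\to H^{i+1}(Y,\cC)\quad\text{is injective.}
\end{equation}

Over the generic point $\xi$ of $Y$, the sum of the residues defines a map of sheaves, and hence a map $\cH^1\cC\to\xi_*\xi^*\cF_n$. It takes values in the subsheaf $\cF_n$. Indeed, an element of $F_{n+1}(L_z)$ comes from $B\{P'\}[1/P']$ for some $P'$ with $B\{P'\}=\cO_z$, and by naturality and additivity its image is its residue in $F_n(B)$. We thus have a map $\res\colon\cH^1\cC\to\cF_n$.

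Now let $\alpha\in H^i(X,\cF_n)$. It vanishes on some $X[1/f]$, since $A_\xi$ is henselian. Take $P$ and $q$ as in Lemma~\ref{lem:curve}, and let $\iota\colon Y\to\Spec A\{P\}$ be the zero section. Multiplying by $[t]$ and taking the boundary gives a map of sheaves $\cF_n\to\iota_*\cH^1\cC$ on $\Spec A\{P\}$. It sends $q^*\alpha$ to a class $\theta\in H^i(Y,\cH^1\cC)$, and $\res(\theta)=\alpha|_A$ by the Cauchy formula. Up to sign, the image of $\theta$ in $H^{i+1}(Y,\cC)$ is the boundary of the restriction of $[t]q^*\alpha$ to $A\{P\}[1/P]$, and this restriction is zero. By \eqref{eq:inj}, $\theta=0$.
\end{proof}

\begin{corollary}\label{cor:P1}
If $A$ is moreover henselian, then $\RG(\P^1_A,\cF_n)$ is the complex
\[
F_n(\cO_\infty)\to\bigoplus_zF_n(L_z)/F_n(\cO_z)
\]
placed in cohomological degrees $0$ and $1$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:coh} to the fibre sequence $\colim_P\RG_{\{P=0\}}(\P^1_A)\to\RG(\P^1_A)\to\RG(\cO_\infty)$.
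\end{proof}

\section{Homotopy modules}\label{sec:hm}

Let $\cK_*$ be the Nisnevich sheaf on $\Sm_R$ associated with $\K_*$, or equivalently with $\K^\MW_*$. For a graded $\cK_*$-module $\cF$, let $\lambda\colon\cF_n(A)\to H^1(\P^1_A,\cF_{n+1})$ send $\alpha$ to the class of the \v Cech cocycle $[t]\alpha$.

\begin{definition}
A graded $\cK_*$-module $\cF$ is a \emph{homotopy module} if, for all $n$ and all essentially smooth henselian local $A$, we have $H^0(\P^1_A,\cF_n)=\cF_n(A)$, the map $\lambda$ is bijective, and $H^i(\P^1_A,\cF_n)=0$ for $i\geq2$.
\end{definition}

\begin{proposition}\label{prop:hm}
The sheaf $\cK_*$ is a homotopy module. So is $\underline\pi_jE(*)$ for every $E\in\MS_R$ and $j\in\Z$.
\end{proposition}

\begin{proof}
In both cases the higher cohomology vanishes by Corollary~\ref{cor:P1}. For $\cK_*$, the map $\lambda$ is, up to sign, that of Proposition~\ref{prop:P1}. Let $\alpha\in H^0(\P^1_A,\cK_n)\subset\K_n(\cO_\infty)$. Applying \eqref{eq:rec2} to $[t-a]\alpha$ gives $\alpha(a)=\alpha(\infty)$ for all $a\in A$. Base changing to the generic point of $\A^1_A$ and taking for $a$ the coordinate, we find that $\alpha$ is generically constant, hence constant.

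For $E$, the descent spectral sequence reduces to exact sequences
\[
0\to H^1(\P^1_A,\underline\pi_jE(n+1))\to\pi_{j-1}E(n+1)(\P^1_A)\to H^0(\P^1_A,\underline\pi_{j-1}E(n+1))\to0.
\]
The first summand of \eqref{eq:pbf} injects into the right term, and the inclusion of the second factors through $\pm\lambda$. So the two summands are identified with the two outer terms.
\end{proof}

In the next proof, we degenerate the action of the squares in $\Gm$ to $0\in\A^1$. A similar device appears in \cite{Log}.

\begin{proposition}\label{prop:ebu}
The cohomology of a homotopy module satisfies smooth blowup excision.
\end{proposition}

\begin{proof}
Write $H(Y)$ for the cohomology, in all degrees and weights, of a presheaf $Y$, reduced if $Y$ is pointed. Write $H(Y[c])$ and $H(Y[c^{\pm1}])$ for the same over $\A^1$ and $\Gm$. The Mayer--Vietoris sequence of $\P^1$, split by multiplication by $[c]$, shows that $H(Y[c])\to H(Y[c^{\pm1}])$ has a retraction that is natural in $Y$. Let $\mathrm{ct}_c\colon H(Y[c^{\pm1}])\to H(Y)$ be this retraction followed by evaluation at $c=0$.

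By \cite[Proposition 2.2]{AHI}, it suffices to treat the blowup of the zero section of $\A^m_X$, for $X$ smooth. Let $e_0,\dots,e_m$ be the coordinate points of $\P=\P^m_X$. Let $B_i$ be the blowup of $\P$ at $e_i$, with its exceptional divisor collapsed to $X$, and let $C_i$ be the cofibre of $B_i\to\P$. We must show that $H(C_0)=0$. Let $\mu_i(c)$ be multiplication by $c^2$ in the affine chart centred at $e_i$. This is an action of $\Gm$ on $B_i\to\P\to C_i$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is trivial on $H(B_i)$. Indeed, the blowup is a $\P^1$-bundle $p$ over $\P^{m-1}_X$, and its cohomology relative to the exceptional section is that of the single sheaf $R^1p_*\cF$. The action on this sheaf is locally trivial, because $[c^2t]=[c^2]+[t]$ and $[c^2]\alpha$ is a coboundary.
\item On $H(C_i)$, it extends to a map $H(C_i)\to H(C_i[c])$ that vanishes at $c=0$. Indeed, $C_i$ can be computed in the affine chart, where the monoid $\A^1$ acts on the blowup square.
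\item $\mu_0(c)\cdots\mu_m(c)$ is the identity of $\P$.
\end{enumerate}
By (b), an invariant class in $H(C_i)$ is zero. By (a), the boundary map $H(B_i)\to H(C_i)$ therefore vanishes, so that $H(C_i)\subset H(\P)$. This holds for every $X$.

Let $y\in H(\P)$. By (a), $z(c)=\mu_i(c)y-y$ lies in $H(C_i[c^{\pm1}])$, and
\[
z(c)+\mu_i(c)z(c')=z(cc')=z(c')+\mu_i(c')z(c).
\]
Put $z_0=\mathrm{ct}_{c'}z(c')\in H(C_i)$. Applying $\mathrm{ct}_{c'}$ and using (b), we get $z(c)+\mu_i(c)z_0=z_0$. In other words, $y+z_0$ is invariant. Hence $\mu_i(c)y$ lies in $H(\P[c])$. Since $X$ is arbitrary, we obtain operators $\mu_i(a)$ on $H(\P)$ for all $a\in\cO(X)$, natural in $X$. The identity (c) holds over $X[c]$ because it holds over $X[c^{\pm1}]$. So $\mu_m(0)\cdots\mu_0(0)$ is the identity of $H(\P)$. As $\mu_0(0)$ kills $H(C_0)$, we are done.
\end{proof}

\begin{construction}[Homotopy modules as motivic spectra]\label{cst:lax}
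Let $\mathcal V$ be the category of Nisnevich sheaves of spectra on $\Sm_R$. For $c\in\mathcal V$, a \emph{lax $c$-spectrum} is a symmetric sequence in $\mathcal V$ with a module structure over $(c^{\otimes n})_{n\geq0}$. By \cite[\S1.3]{AI}, the functor $E\mapsto(E(n))_{n\geq0}$ identifies $\MS_R$ with the category of lax $\T$-spectra $(E_n)$ whose terms satisfy smooth blowup excision and such that $E_n\simeq\mathrm{Hom}(\T,E_{n+1})$.

Restriction along $\partial$ turns lax $\Gm$-spectra into lax $\T$-spectra. The retraction $r$ lifts every $E\in\MS_R$ to a lax $\Gm$-spectrum, in which $a\in\Gm$ acts by $[a]$. Since $\Gm$ is connective in $\mathcal V$, lax $\Gm$-spectra can be truncated termwise.

A homotopy module $\cF$ defines a discrete lax $\Gm$-spectrum $(\cF_n)_{n\geq0}$, where transpositions act by $\epsilon$ and $a\in\Gm$ acts by $[a]$. Its underlying lax $\T$-spectrum belongs to $\MS_R$ by Proposition~\ref{prop:ebu}, and we denote it by $\cF$ again. For $\cF=\underline\pi_jE(*)$, it is the termwise homotopy object of $E$.
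\end{construction}

The next theorem is an analogue of Morel's stable connectivity theorem \cite{Morel2}. Over a field, there is also a logarithmic version due to Binda and Merici \cite{BM}.

\begin{theorem}[Stable connectivity]\label{thm:conn}
Let $X\in\Sm_R$, let $E=\Sigma^\infty_{\P^1}X_+$, and let $A$ be an essentially smooth local $R$-algebra. Then $E(n)(A)$ is connective for all $n\in\Z$.
\end{theorem}

\begin{proof}
Postnikov towers converge in $\mathcal V$, and $\MS_R$ is closed under limits and extensions of lax $\T$-spectra. By Proposition~\ref{prop:hm} and Construction~\ref{cst:lax}, the termwise connective cover $\tau_{\geq0}E$ therefore belongs to $\MS_R$. The tautological point of $\Omega^\infty E(0)(X)$ lifts to it, so $E$ is a retract of $\tau_{\geq0}E$. Thus $\underline\pi_jE(n)=0$ for $j<0\leq n$. The isomorphisms $\lambda$ extend this to all $n$, and we conclude by Theorem~\ref{thm:coh}(ii).
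\end{proof}

\section{The zero line}

\begin{lemma}\label{lem:end}
Let $\psi\colon\cK_n\to\cK_n$, for $n\geq0$, be additive maps of sheaves that commute with $\lambda$ and satisfy $\psi(1)=1$. Then $\psi$ is the identity.
\end{lemma}

\begin{proof}
Let $A$ be an essentially smooth henselian local $R$-algebra and $\alpha\in\K_n(A)$. For $c\in A^\times$, the automorphism $t\mapsto ct$ of $\P^1_A$ takes $\lambda(\alpha)$ to $\lambda(\an c\alpha)$. So $\psi$ commutes with $\an c$.

The section $\delta(t)=\psi([t]\alpha)-[t]\psi(\alpha)$ over $\Gm$ has trivial class in $H^1(\P^1_A,\cK_{n+1})$. Hence $\delta=a+b$, with $a$ defined on $\A^1$ and $b$ on $\P^1-0$. The identity $\delta(c^2t)=\delta(c^2)+\delta(t)$ on $\Gm\times\Gm$ gives
\[
a(c^2t)-a(t)=\delta(c^2)+b(t)-b(c^2t).
\]
The two sides glue to a section over $\Gm\times\P^1$. It is independent of $t$ and vanishes at $t=0$, so $a(c^2t)=a(t)$. By Theorem~\ref{thm:coh}(i), this holds for $c\in\A^1$, and setting $c=0$ shows that $a$ is constant. By symmetry so is $b$, whence $\delta=\delta(1)=0$.

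Thus $\psi$ fixes the elements $\an c[a_1]\cdots[a_n]$, and these generate $\K_n(A)$.
\end{proof}

\begin{theorem}\label{thm:inf}
For every essentially smooth local $R$-algebra $A$, the map $\sigma_A$ is an isomorphism.
\end{theorem}

\begin{proof}
The map $\sigma\colon\cK_*\to\underline\pi_0\1(*)$ is a map of homotopy modules, hence of motivic spectra. The section $1\in\cK_0(R)$ defines a map $\1\to\cK$ in $\MS_R$. On homotopy sheaves, it induces maps $\phi\colon\underline\pi_0\1(n)\to\cK_n$ for $n\geq0$. They commute with $\lambda$, which is induced by the structure maps of the lax $\T$-spectra. By Lemma~\ref{lem:end}, $\phi\sigma$ is the identity.

By Theorem~\ref{thm:conn}, there is a truncation map $\1\to\underline\pi_0\1$ in $\MS_R$. It agrees with the composite $\1\to\cK\to\underline\pi_0\1$, as both classify the section $1$. So $\sigma\phi$ is the identity too.

Thus $\sigma$ is an isomorphism of sheaves in degrees $n\geq0$, and then in all degrees because it commutes with the isomorphisms $\lambda$. Now apply Theorem~\ref{thm:coh}(ii) to both sides.
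\end{proof}

To treat finite residue fields, we adapt the transfer argument of \cite{Kerz2}.

\begin{lemma}\label{lem:eq}
Let $A$ be any local derived ring. Let $F$ be either $\pi_jE(n)$ for some $E\in\MS_A$, or $\GW(\pi_0(-))$. Then
\[
F(A)\to F(A(s))\rightrightarrows F(A(s_1)(s_2))
\]
is an equalizer diagram. The same holds for $F=\K^\MW_n$ if the residue field $k$ of $A$ is infinite.
\end{lemma}

\begin{proof}
In the first two cases, there are maps $\tr_P\colon F(A\{P\})\to F(A)$, natural in $A$, with the following property: if $P$ and $P'$ are monic of degrees $2m+1$ and $2m$, then $\tr_P-\tr_{P'}$ is the identity on classes coming from $F(A)$.

For $\GW$, take the Scharlau transfer along the coefficient of $t^{\deg P-1}$ in $A[t]/P$. The span of $1,\dots,t^{m-1}$ is a sublagrangian, which shows that $\tr_P(1)-\tr_{P'}(1)=\an1$.

For $\pi_jE(n)$, put $\tr_P(\alpha)=\res_P([P]\alpha)$. Let $d=\deg P$ and $w=P/t^d$, so that $[P]-[t^d]$ is $[w]$ or $[w]+\eta[t^{-1}][w]$, according to the parity of $d$. This class extends over $\infty$ by Construction~\ref{cst:E}, since $w(\infty)=1$, so its residue vanishes. The property now follows from $[t^{2m+1}]=[t^{2m}]+[t]$.

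Let $\alpha\in F(A(s))$ be such that $\alpha(s_1)=\alpha(s_2)$. Then $\alpha$ is defined over $A[s,1/g]$, and the equality holds over $A(s_2)[s_1,1/g']$, for polynomials $g$ and $g'$ with nonzero reductions. Choose $P$ and $P'$ over $A$ as above, with reductions prime to those of $g$ and $g'$. This is possible because only finitely many irreducible polynomials over $k$ must be avoided. By naturality, $\tr_P\alpha-\tr_{P'}\alpha\in F(A)$ maps to $\alpha(s_2)$. The same operators show that $F(A)\to F(A[s,1/g])$ is injective for every such $g$.

If $k$ is infinite, evaluation at a generic element of $A$ can be used instead of $\tr_P-\tr_{P'}$. This proves the last assertion.
\end{proof}

Hence, for every local derived ring $A$, the map $\sigma_{A(s)}$ restricts to a ring map
\[
\hat\sigma_A\colon\hat\K^\MW_*(A)\to\pi_0\map(\1_A,\T^{\otimes*}).
\]
It extends $\sigma_A$, and it coincides with $\sigma_A$ when the residue field is infinite.

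\begin{theorem}[The zero line]\label{thm:main}
Let $A$ be a local derived ring that is ind-smooth over a derived ring of Krull dimension $0$. Then $\map(\1_A,\T^{\otimes n})$ is connective for all $n\in\Z$, and $\hat\sigma_A$ is an isomorphism.
\end{theorem}

\begin{proof}
By continuity, we may assume that $A$ is a local ring of a smooth scheme over a zero-dimensional local derived ring $R_0$. Then $A(s)$ and $A(s_1)(s_2)$ are essentially smooth over $R=R_0(s)$, which is zero-dimensional and has infinite residue field. Theorems~\ref{thm:conn} and~\ref{thm:inf} apply to these two rings, and Lemma~\ref{lem:eq} gives the result for $A$.
\end{proof}

\begin{corollary}\label{cor:GW}
For $A$ as in Theorem~\ref{thm:main}, we have $\pi_0\map(\1_A,\1_A)=\GW(\pi_0A)$. For $A=\Z/4$, this group is $\Z\oplus\Z/4$, with torsion subgroup generated by $\an{-1}-1$.
\end{corollary}

\begin{proof}
For local rings with infinite residue field, $\K^\MW_0=\GW$ by \cite{Sch} and \cite[Theorem 1.3]{RS}; see \cite[Remarks 5.8 and 5.9]{Hoy}. By Lemma~\ref{lem:eq}, we get $\hat\K^\MW_0=\GW$ for all local rings.

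The group $\GW(\Z/4)$ is generated by $\an1$ and $\an{-1}$. As $-1$ is a sum of four squares, Euler's identity gives $4\an{-1}=4$. On the other hand, a form $b$ on $M$ defines a $\Z/4$-valued quadratic form $x\mapsto b(x,x)$ on $M/2M$. Its Brown invariant is a homomorphism $\GW(\Z/4)\to\Z/8$ sending $\an{-1}-1$ to $-2$.
\end{proof}

\section{Singular local rings}

Over a singular base of positive dimension, higher homotopy sheaves contribute to the zero line.

\begin{proposition}\label{prop:counter}
\leavevmode
\begin{enumerate}
\item If $A$ is the local ring of an irreducible nodal cubic over $\C$ at its node, then $\sigma_A$ is not surjective in degree $-2$.
\item If $A$ is the henselization of $\C[x,y,z]/(xyz+x^4+y^4+z^4)$ at the origin, then $\sigma_A$ is not surjective in degree $-4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E=\mathrm L_{\A^1}\1$. Over a $\Q$-scheme, every motivic spectrum is $\A^1$-invariant modulo each prime \cite[Theorem 2.2.3, Remark 1.1.5]{Bur}. So the fibre of $\1\to E$ is rational, and every torsion class in $\pi_0E(n)(A)$ lifts to $\pi_0\1(n)(A)$. It thus suffices to find a torsion class in $\pi_0E(n)(A)$ that does not come from $\K^\MW_n(A)$.

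The presheaves $E(n)$ satisfy cdh descent \cite{Cis}. Over every field of characteristic $0$, we have
\[
\pi_{3,2}E=\Z/24\cdot\nu,\qquad\pi_{5,4}E=0,\qquad\pi_{6,4}E=\Z/2\cdot\nu^2
\]
by \cite{RSO1,RSO2}. The homotopy sheaves of $E$ on $\Sm_\C$ are unramified, and $\C$-varieties are cdh-locally smooth. Hence the cdh sheaves associated with $\pi_1E(-2)$, $\pi_1E(-4)$ and $\pi_2E(-4)$ are $\Z/24$, $0$ and $\Z/2$. Recall also that constant sheaves have no higher cdh cohomology on smooth $\C$-schemes, and that the cdh cohomological dimension is at most the Krull dimension.

(i) The normalization square gives $H^1_{\mathrm{cdh}}(A,\Z/24)=\Z/24$. This group injects into $\pi_0E(-2)(A)$ by the descent spectral sequence. But $\K^\MW_{-2}(A)$ is killed by $1+\an{-1}=2$.

(ii) The blowup of the closed point is regular, and its exceptional divisor is a triangle of lines. So $H^2_{\mathrm{cdh}}(A,\Z/2)=\Z/2$. By the descent spectral sequence, we get a class of order $2$ in $\pi_0E(-4)(A)$ that vanishes at the closed point. On the other hand, every unit of $A$ is a square, so $\K^\MW_{-4}(A)=\{0,\eta^4\}$, and $\eta^4$ does not vanish at the closed point.
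\end{proof}

\end{document}
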